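# Igusa's conjecture on exponential sums, via a vanishing theorem on jet spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1978 Igusa conjectured that the exponential sums modulo $p^m$ of a homogeneous polynomial decay, uniformly in $p$, at the rate given by the numerical data of an embedded resolution. We prove this conjecture. For $m\ge2$ we also remove the homogeneity assumption. The main step is a vanishing theorem for the exponentially twisted cohomology of jet spaces. It is proved by passing to a cyclic cover of the disc and degenerating that cover to a node.

## 1. Introduction

### 1.1. The conjecture

Let $K\subset\mathbb C$ be a number field with ring of integers $\mathcal O$. Let $f\in\mathcal O[x_1,\dots,x_n]$ be nonconstant, and let $Z\subset\mathbb A^n_{\mathcal O}$ be a closed subscheme.

Let $L$ be a non-archimedean local field of any characteristic, with a homomorphism $\mathcal O\to\mathcal O_L$. Write $\varpi$ for a uniformizer and $\kappa$ for the residue field, which has $q$ elements and characteristic $p$. An additive character $\psi$ of $L$ has *conductor* $m$ if it is trivial on $\varpi^m\mathcal O_L$ but not on $\varpi^{m-1}\mathcal O_L$. Put
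$$S^Z_{L,\psi}=\int_{\{x\in\mathcal O_L^n\,:\,\bar x\in Z(\kappa)\}}\psi(f(x))\,dx,$$
where $\mathcal O_L^n$ has volume $1$. For $L=\mathbb Q_p$ and $Z=\mathbb A^n$, this is the normalized exponential sum of $f$ modulo $p^m$.

Choose a squarefree $P\in K[T]$ vanishing at all critical values of $f$. If $f$ is weighted homogeneous, always meaning with positive weights, take $P=T$. Let $h:Y\to\mathbb A^n_K$ be a log resolution of $D=\{P(f)=0\}$. Thus $Y$ is smooth, $h$ is projective and an isomorphism outside $D$, and
$$h^*D=\sum N_iE_i,\qquad K_{Y/\mathbb A^n}=\sum(\nu_i-1)E_i,$$
where $\sum E_i$ has simple normal crossings.

Call $E_i$ *essential* if $(N_i,\nu_i)\ne(1,1)$. As usual, we require the inessential divisors to be pairwise disjoint. Define
$$\sigma_Z(h)=\min\{\nu_i/N_i:\ E_i\text{ essential},\ h(E_i)\cap Z_K\neq\emptyset\},\qquad \sigma(h)=\sigma_{\mathbb A^n}(h).$$
We assume this set is nonempty. Otherwise $f$ has no critical point on $Z_K$, and the sums vanish for $m\ge2$ and large $p$.

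Igusa proved that for $\sigma<\sigma(h)$ and a *fixed* $p$-adic field, the sums are $O(q^{-m\sigma})$. He conjectured that the constant is independent of $p$ when $f$ is homogeneous [Ig, pp. 2 and 170]. He stated this for $\sigma(h)>2$, the range needed for his adelic Poisson formula. We follow the formulation in the introduction of [CN].

### 1.2. Previous results

The conjecture was known in the following cases:

- smooth projective hypersurfaces [Ig];
- Newton non-degenerate polynomials [DS, Cl, CaN];
- the case $m=1$ [Cl];
- polynomials in three variables [NV].

Cluckers, Mustață and Nguyen [CMN] proved the uniform bound for all $f$ with the log canonical threshold as exponent. This settles the case $\sigma(h)\le1$. The case $\sigma(h)>1$, in which the singularities are rational, remained open. It contains the whole range considered by Igusa.

For rational singularities, the best general estimate is due to Nguyen [Ng, Theorem B]:
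$$|S^Z_{L,\psi}|\le Cm^{n-1}q^{-(m-1)\sigma_L-1/2}.$$
Here $\sigma_L\ge\sigma_Z(h)$ is the asymptotic decay rate over $L$. This exceeds $Cm^{n-1}q^{-m\sigma_L}$ by the unbounded factor $q^{\sigma_L-1/2}$.

For weighted homogeneous isolated singularities of degree $d$ and weights $w_i$, Nguyen and Yasuda [NY, Main Theorem 2] obtained the exponent $\sum w_i/d$. They assume a lower bound on $d$ in terms of the weights.

### 1.3. Results

**Theorem A.** *There are constants $C,p_0$ such that*
$$|S^Z_{L,\psi}|\le C\,m^{n-1}q^{-m\sigma_Z(h)}$$
*for all $L$ with $p\ge p_0$ and all $\psi$ of conductor $m\ge2$. If $f$ is weighted homogeneous and $Z=\mathbb A^n$, this also holds for $m=1$.*

**Corollary B (Igusa's conjecture).** *Let $f\in\mathbb Z[x_1,\dots,x_n]$ be homogeneous or weighted homogeneous, and let $\sigma<\sigma(h)$. There is a constant $C$ such that*
$$\Big|N^{-n}\sum_{x\in(\mathbb Z/N)^n}e^{2\pi i af(x)/N}\Big|\le CN^{-\sigma}$$
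*for all $N\ge1$ and all $a$ prime to $N$. For arbitrary $f$, the same holds for all squareful $N$.*

We also remove the hypothesis on the degree from the theorem of Nguyen and Yasuda.

**Theorem C.** *Let $f$ be weighted homogeneous of degree $d$ for positive integer weights $w_i$, with critical locus $\{0\}$. There are $C,p_0$ such that*
$$|S^Z_{L,\psi}|\le Cq^{-m(w_1+\dots+w_n)/d}$$
*for all $Z$, all $p\ge p_0$ and all $m\ge2$. For $Z=\mathbb A^n$, this also holds for $m=1$.*

The geometric result behind Theorem A is the following. Write $[t^b]$ for the coefficient of $t^b$. For $m\ge2$, put
$$J=(\mathbb C[t]/t^m)^n,\qquad F(x)=[t^{m-1}]f(x(t)),$$
$$\Gamma=\{x\in J:\ x(0)\in Z(\mathbb C),\ \operatorname{Re}F(x)\le0\}.$$

**Theorem D.** *For all sufficiently large primes $\ell$,*
$$H^j_c(\Gamma;\mathbb F_\ell)=0\qquad\text{for }j>2m\,(n-\sigma_Z(h)).$$

Later variants of Igusa's conjecture replace $\sigma_Z(h)$ by the motivic oscillation index, the minimal exponent, or a bound in terms of degrees [CMN, CN]. We do not prove those variants in general. Theorem A gives the first one whenever some resolution has $\sigma_Z(h)$ equal to the motivic oscillation index.

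### 1.4. Method

The plan resembles the proof of Sabbah's Kodaira–Saito vanishing theorem for the irregular Hodge filtration [Sa]. There, rescaling the phase makes exponentially twisted objects behave like tame ones, and vanishing is then obtained from a cyclic cover.

We carry out two loosely analogous steps on $J$, though no theorem of [Sa] is needed. The rescaling is $t\mapsto\lambda t$, and the cyclic cover is a cover of the $t$-disc. The role of Hodge-theoretic strictness is played by Steenrod's power operation. That part is modelled on the equivariant pair-of-pants product of Seidel [Se] and Shelukhin–Zhao [SZ], in view of the analogy between contact loci and Floer cohomology in [BFLN].

A resolution directly gives only the exponent $(m-1)\sigma$. A cyclic cover of degree $\ell$ degenerates to two discs meeting at a node. They carry jets of orders $\ell(m-1)$ and $\ell$. The direct estimate for the two discs together is $\ell m\sigma-O(1)$. Dividing by $\ell$ and letting $\ell$ grow gives $m\sigma$.

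## 2. Admissible exponents

In Sections 2 and 3 we work over $\mathbb C$. Varieties are reduced and carry the classical topology. Homology and cohomology have coefficients in $\mathbb F_\ell$.

A *stratification* is a finite partition into locally closed subvarieties, ordered so that each initial union is closed.

Let $g$ be a regular function on a variety $X$. Call $(X,g)$ *null* if
$$H^*_c(\{x\in X:\operatorname{Re}g(x)\le c\})=0$$
for all $c\in\mathbb R$ and all primes $\ell$. We use four facts.

- **(N1)** The line $\mathbb C$ with a nonconstant affine function is null, since a closed half-plane has no compactly supported cohomology.
- **(N2)** If all fibres of a morphism $X\to B$ are null, then $X$ is null. This follows from the Leray spectral sequence with compact supports.
- **(N3)** If $(X,g)$ is null, then so is $(X\times X',g+g')$ for every $(X',g')$. This follows from (N2).
- **(N4)** If the total space of a complex vector bundle over $X$ is null for the pullback of $g$, then $(X,g)$ is null. This is the Thom isomorphism.

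For $z\in\mathbb C^n$, let $A_r(z)$ be the space of $x\in(\mathbb C[t]/t^{r+1})^n$ with $x(0)=z$. For $1\le b\le r$, put $f_b(x)=[t^b]f(x(t))$.

**Definition 2.1.** A number $\sigma>0$ is *admissible* for $(f,Z)$ if the following holds for every $z\in Z$, every $b\ge1$ and all sufficiently large $r$. The space $A_r(z)$ has a stratification in which each stratum either is null for $f_b$ or has dimension at most $n(r+1)-b\sigma$.

Only critical points $z$ matter. Indeed, $f_b$ is $\nabla f(z)\cdot[t^b]x$ plus a function of the lower coefficients of $x$. So $A_r(z)$ is null if $\nabla f(z)\ne0$.

**Proposition 2.2.** *Every positive $\sigma\le\sigma_Z(h)$ is admissible.*

The proof uses the contact strata of [DL, BFLN]. We give the details because we need cohomology groups, not only classes in a Grothendieck ring.

*Proof.* Fix a critical point $z\in Z$ and an integer $b\ge1$. Near $h^{-1}(z)$, the divisor of $(f-f(z))\circ h$ is $\sum N_iE_i$. For a vector $k=(k_i)$ indexed by the essential divisors, write
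$$N(k)=\sum N_ik_i,\qquad\nu(k)=\sum\nu_ik_i.$$

*Step 1: the strata.* By [KoM, Lemma 2.62], there is an effective exceptional divisor whose negative is $h$-very ample. Add to it the pullbacks of the multiple components of $D$. The result is a divisor $\sum a_iE_i$ supported on the essential divisors.

Choose polynomials $g_0,\dots,g_s$ that generate $\mathcal O_Y(-\sum a_iE_i)$ and embed $Y$ in $\mathbb A^n\times\mathbb P^s$. The map $h$ is an isomorphism away from their common zeros. Hence $a_i\ge1$ for every essential $i$.

For a jet $x$, put $e(x)=\min_j\operatorname{ord}g_j(x)$. The codimension of the contact loci of a nonzero ideal tends to infinity [Mu]. So we can choose $e_0$ such that $\{e>e_0\}$ has codimension at least $b\sigma$ in the space of all $r$-jets, for every $r\ge e_0$. Its intersection with $A_r(z)$ is our first stratum.

Put $e_1=e_0\max\nu_i$ and take $r\ge\max(b,2e_1)$. If $e(x)=e\le e_0$, any arc representing $x$ lifts uniquely to the arc
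$$\big(x,[t^{-e}g_0(x):\dots:t^{-e}g_s(x)]\big)\tag{2.1}$$
on $Y$. Modulo $t^{r+1-e}$, this lift depends only on the jet $x$. Its contact orders $k_i$ with the essential divisors satisfy $\sum a_ik_i=e$, so they too depend only on $x$.

Using the polynomial representative of degree at most $r$ gives a morphism $\lambda$ from $\{e(x)=e\}$ to the $r$-jets of $Y$, with $h\circ\lambda=\mathrm{id}$. The functions $k_i$ are therefore upper semicontinuous on $\{e(x)=e\}$. A positive combination of them is constant, so they are locally constant.

Let $X_k\subset A_r(z)$ be the locus with contact vector $k$. These loci, ordered by decreasing $e$, complete the stratification.

*Step 2: comparison with $Y$.* Let $X'_k$ be the variety of $r$-jets $y$ on $Y$ with $h(y(0))=z$ and contact vector $k$. Then $h$ maps $X'_k$ to $X_k$, and $\lambda$ is a section.

By (2.1), every $y\in X'_k$ above $x$ agrees with $\lambda(x)$ modulo $t^{r+1-e_1}$. Since $2(r+1-e_1)>r$, the jets satisfying this congruence form the vector space
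$$\lambda(x)^*T_Y\otimes(t^{r+1-e_1})/(t^{r+1}).$$
All of them lie in $X'_k$. Those above $x$ form the kernel of $dh$ on this space.

The determinant of $dh$ along $\lambda(x)$ has order $\sum(\nu_i-1)k_i\le e_1$. By the Smith normal form, the kernel has exactly this dimension. Thus $X'_k\to X_k$ is a vector bundle of rank $\sum(\nu_i-1)k_i$.

*Step 3: each stratum is small or null.* We have $\dim X'_k\le n(r+1)-\sum k_i$. If $X_k$ is nonempty, then $k_i>0$ only when $E_i$ meets $h^{-1}(z)$. Therefore
$$\dim X_k\le n(r+1)-\nu(k)\le n(r+1)-\sigma N(k).$$
This is the required bound when $N(k)\ge b$.

Suppose instead that $c=b-N(k)\ge1$. By (N2) and (N4), it suffices to show that the jets in $X'_k$ with a fixed origin form a null variety. Let $I\ne\emptyset$ index the divisors through that origin. Choose analytic coordinates there with
$$f\circ h=f(z)+\prod_{i\in I}y_i^{N_i}.$$
For essential $i\in I$, the series $y_i(t)$ has order exactly $k_i$. The other coordinates are arbitrary series without constant term.

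If $I$ contains an inessential index $i$, it contains only one. With all other coefficients fixed, $f_b\circ h$ is then a nonconstant affine function of $[t^c]y_i$. If all indices in $I$ are essential, the same is true of $[t^{k_i+c}]y_i$ for any $i\in I$. In both cases (N1) and (N2) apply. ∎

**Proposition 2.3.** *In the setting of Theorem C, the number $\sigma=\sum w_i/d$ is admissible for $(f,\mathbb C^n)$.*

*Proof.* Only $z=0$ matters. Every variable occurs in $f$ and there is no linear term, so $w_i<d$ for all $i$.

Stratify $A_r(0)$ by $\theta(x)=\min_i\operatorname{ord}(x_i)/w_i$, taking $\{\theta\ge b/d\}$ as a single stratum. That stratum has dimension
$$n(r+1)-\sum\lceil bw_i/d\rceil\le n(r+1)-b\sigma.$$

Now fix $\theta<b/d$. Also fix the leading vector $c\ne0$ given by $c_i=[t^{\theta w_i}]x_i$, with $c_i=0$ when $\theta w_i\notin\mathbb Z$. Choose $i$ with $\partial_if(c)\ne0$. Then $\partial_if(x)$ has order exactly $\theta(d-w_i)$. Hence $\rho=b-\theta(d-w_i)$ is an integer with $\theta w_i<\rho\le b$.

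Replacing $x_i$ by $x_i+at^\rho$ preserves $\theta$ and $c$. In the Taylor expansion of $f$, the term in $a^j$ has order at least $\theta d+j(b-\theta d)$, which exceeds $b$ for $j\ge2$. So $f(x)$ changes by $a\,\partial_if(c)\,t^b$ modulo $t^{b+1}$. The stratum is null by (N1) and (N2). ∎

## 3. The vanishing theorem

**Theorem 3.1.** *Let $\sigma$ be admissible for $(f,Z)$, let $m\ge2$, and let $\ell$ be prime. Then*
$$H_i(J,J\setminus\Gamma;\mathbb F_\ell)=0\qquad\text{for }i<2m\sigma-4n/\ell.$$

Since $i$ is an integer, for large $\ell$ the vanishing holds for all $i<2m\sigma$. Alexander duality gives $H_i(J,J\setminus\Gamma)\cong H_c^{2mn-i}(\Gamma)$. Hence, for large $\ell$,
$$H^j_c(\Gamma;\mathbb F_\ell)=0\qquad\text{for }j>2m(n-\sigma).\tag{3.1}$$
So Theorem 3.1 and Proposition 2.2 imply Theorem D.

### 3.1. Jets on a node

For $a,b\ge1$, let $W$ be the vector space of triples $(z,\xi,\eta)$, where
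$$z\in\mathbb C^n,\qquad \xi(u)=\sum_{j=1}^b\xi_ju^j,\qquad\eta(v)=\sum_{j=1}^a\eta_jv^j,$$
with all $\xi_j,\eta_j\in\mathbb C^n$. Put
$$G(z,\xi,\eta)=[u^b]f(z+\xi(u))+[v^a]f(z+\eta(v)),$$
$$\Gamma_W=\{z\in Z,\ \operatorname{Re}G\le0\}\subset W.$$

**Lemma 3.2.** *We have $H_i(W,W\setminus\Gamma_W)=0$ for $i<2(a+b)\sigma-4n$.*

*Proof.* Fix $z\in Z$ and a large $r$. On $A_r(z)\times A_r(z)$, take the product of the stratifications for $f_b$ and $f_a$. By (N3), each stratum either is null for $f_b+f_a$ or has dimension at most $2n(r+1)-(a+b)\sigma$.

So the set $\{\operatorname{Re}(f_b+f_a)\le0\}$ has no compactly supported cohomology above degree $4n(r+1)-2(a+b)\sigma$. This set is the product of $\mathbb C^{n(2r-a-b)}$ with the fibre of $\Gamma_W$ over $z$. The fibre therefore has none above degree $2n(a+b)+4n-2(a+b)\sigma$.

The Leray spectral sequence over $Z$ adds at most $2n$ to this bound. Since $\dim_{\mathbb R}W=2n(a+b)+2n$, Alexander duality gives the claim. ∎

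### 3.2. The cyclic cover

From now on, take
$$b=\ell(m-1),\qquad a=\ell,\qquad\text{so that }a+b=\ell m.$$
Let $\mu$ be the group of $\ell$-th roots of unity. It acts on $W$ by
$$\zeta\cdot(z,\xi(u),\eta(v))=(z,\xi(\zeta u),\eta(\zeta^{-1}v)),$$
preserving $G$ and $\Gamma_W$. It acts on $J^\ell=\prod_{\zeta\in\mu}J$ by cyclic permutation, and trivially on $J$. Let $\Delta:J\to J^\ell$ be the diagonal.

Identify $J$ with the space of vector polynomials of degree less than $m$. Define
$$\iota:J\to W,\qquad\iota(x)=\big(x(0),\ x(u^\ell)-x(0),\ 0\big).$$
Its image is fixed by $\mu$, and $G\circ\iota=F$. In particular, $\iota^{-1}(\Gamma_W)=\Gamma$.

**Lemma 3.3.** *For every compact set $B\subset W\setminus\Gamma_W$, there is a $\mu$-equivariant linear map $\Phi:W\to J^\ell$ with*
$$\Phi\circ\iota=\Delta,\qquad\Phi(B)\cap\Gamma^\ell=\emptyset.$$

*Proof.* Let $0<\epsilon<1$, and choose $\delta$ with $\delta^\ell=-(-\epsilon)^m$. Since $m\ge2$, we have $|\delta|<\epsilon^{1/\ell}<1$ and $|\delta|/\epsilon^{1/\ell}\to0$ as $\epsilon\to0$.

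To $w=(z,\xi,\eta)$, associate the Laurent polynomial
$$\gamma(u)=z+\xi(u)+\eta(\delta/u).$$
The function $t=u^\ell-\epsilon$ is a local coordinate at each of its $\ell$ zeros. Taking the jets of $\gamma$ at these zeros defines an equivariant linear map
$$\Psi_\epsilon:W\to J^\ell,\qquad\Psi_\epsilon(w)_\zeta=\gamma\big(\zeta(\epsilon+t)^{1/\ell}\big)\bmod t^m.$$

We claim that, uniformly on compact subsets of $W$ as $\epsilon\to0$,
$$\Psi_\epsilon(w)_\zeta(0)\to z,\qquad\frac1\ell\sum_{\zeta\in\mu}F(\Psi_\epsilon(w)_\zeta)\to G(w).\tag{3.2}$$

The first limit holds because both $u$ and $\delta/u$ tend to $0$ at the zeros of $t$. For the second, use $F(x)=\operatorname{Res}_{t=0}f(x)\,dt/t^m$ and the residue theorem:
$$\frac1\ell\sum_\zeta F(\Psi_\epsilon(w)_\zeta)=\frac1{2\pi i}\Big(\oint_{|u|=1}-\oint_{|u|=|\delta|}\Big)f(\gamma(u))\,\frac{u^\ell}{(u^\ell-\epsilon)^m}\,\frac{du}u.$$
The right side is the mean of $f(\gamma)\,u^\ell/(u^\ell-\epsilon)^m$ on the outer circle minus its mean on the inner circle.

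On the outer circle, $\gamma\to z+\xi(u)$ and $u^\ell/(u^\ell-\epsilon)^m\to u^{-b}$. So the outer mean tends to $[u^b]f(z+\xi(u))$.

On the inner circle, write $u=\delta/v$ with $|v|=1$. Then $\gamma\to z+\eta(v)$, and
$$\frac{u^\ell}{(u^\ell-\epsilon)^m}=\frac{-v^{-\ell}}{(1-\delta^\ell v^{-\ell}/\epsilon)^m}\longrightarrow-v^{-\ell}.$$
So the inner mean tends to $-[v^a]f(z+\eta(v))$. This proves (3.2).

Next write $W=\iota(J)\oplus W'$, where $W'$ is spanned by the remaining monomials in $\xi$ and $\eta$. Let $T_\epsilon$ act by $x(t)\mapsto x(t-\epsilon)$ on $\iota(J)$ and by the identity on $W'$. It is equivariant and tends to the identity. So $\Phi_\epsilon=\Psi_\epsilon\circ T_\epsilon$ also satisfies (3.2).

The Laurent polynomial attached to $T_\epsilon\iota(x)$ is $x(u^\ell-\epsilon)=x(t)$. Hence $\Phi_\epsilon\circ\iota=\Delta$.

Finally, the continuous function $\max(\operatorname{dist}(z,Z),\operatorname{Re}G)$ has a positive lower bound on $B$. By (3.2), we have $\Phi_\epsilon(B)\cap\Gamma^\ell=\emptyset$ for small $\epsilon$. ∎

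### 3.3. Proof of Theorem 3.1

Write $H^\mu_*$ and $H_\mu^*$ for Borel equivariant homology and cohomology. We recall the construction of the Steenrod powers [SE, Chapter VII], [Ha, §4.L].

For $U$ open in $J$, a class $\alpha\in H^i(J,U)$ has an external power
$$\operatorname{St}(\alpha)\in H_\mu^{\ell i}\big((J,U)^\ell\big).$$
Its restriction to the diagonal lies in $H^*(B\mu)\otimes H^*(J,U)$. The component of this restriction in $H^{(\ell-1)i}(B\mu)\otimes H^i(J,U)$ is a generator tensored with $\alpha$. This is the identity $P^0=\mathrm{id}$. In particular, $\Delta^*\operatorname{St}(\alpha)\ne0$ whenever $\alpha\ne0$.

Suppose that $H_i(J,J\setminus\Gamma)\ne0$. Take $U=J\setminus\Gamma$, so that $(J,U)^\ell=(J^\ell,J^\ell\setminus\Gamma^\ell)$. By duality over $\mathbb F_\ell$, there is a class $c\in H^\mu_{\ell i}(J,J\setminus\Gamma)$ with
$$\Delta_*c\ne0\quad\text{in }H^\mu_{\ell i}(J^\ell,J^\ell\setminus\Gamma^\ell).$$

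We claim that $\iota_*c\ne0$ in $H^\mu_{\ell i}(W,W\setminus\Gamma_W)$. Suppose not. Singular chains have compact support, so there is a compact $\mu$-invariant set $B\subset W\setminus\Gamma_W$ with two properties:

- $c$ is the image of a class $c'\in H^\mu_{\ell i}(J,\iota^{-1}B)$;
- $\iota_*c'=0$ in $H^\mu_{\ell i}(W,B)$.

Lemma 3.3 gives an equivariant map of pairs $\Phi:(W,B)\to(J^\ell,J^\ell\setminus\Gamma^\ell)$ with $\Phi\circ\iota=\Delta$. Then $\Delta_*c=\Phi_*\iota_*c'=0$, a contradiction.

Thus $H^\mu_{\ell i}(W,W\setminus\Gamma_W)\ne0$. By the spectral sequence of the Borel construction, $H_j(W,W\setminus\Gamma_W)\ne0$ for some $j\le\ell i$. Lemma 3.2 now gives $\ell i\ge2\ell m\sigma-4n$. ∎

## 4. Rescaling and sums over finite fields

Let $R=\mathcal O[1/M]$, where the integer $M$ may be replaced by a multiple whenever needed. Let $\kappa$ be a finite field over $R$ with $q$ elements, and let $\bar\psi$ be a nontrivial additive character of $\kappa$.

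**Lemma 4.1.** *Let $V$ be an affine $R$-scheme of finite type with a $\mathbb G_m$-action. Let $g$ be a function on $V$ with $g(\lambda v)=\lambda^dg(v)$, where $d\ge1$. Suppose that, for some prime $\ell$ and some integer $w$,*
$$H_c^j(\{v\in V(\mathbb C):\operatorname{Re}g(v)\le0\};\mathbb F_\ell)=0\qquad\text{for }j>w.$$
*Then there is a constant $C$ such that, for all $(\kappa,\bar\psi)$ of sufficiently large characteristic,*
$$\Big|\sum_{v\in V(\kappa)}\bar\psi(g(v))\Big|\le Cq^{w/2}.$$

*Proof.* Invert $\ell d$ in $R$. The sheaves $\mathcal F^j=R^jg_!\mathbb F_\ell$ on $\mathbb A^1_R$ are constructible, and their formation commutes with base change.

The action trivializes the pullback of $g$ along the map $\mathbb G_m\to\mathbb A^1$, $\lambda\mapsto\lambda^d$. So over every geometric point of $\operatorname{Spec}R$, the sheaf $\mathcal F^j$ is lisse on $\mathbb G_m$ and is trivialized by this Kummer cover.

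First work over $\mathbb C$. For the half-plane $\Pi=\{\operatorname{Re}\le0\}$, we have $\Pi\setminus\{0\}\cong[0,1]\times\mathbb R$. Hence $H_c^0(\Pi,\mathcal F^j)$ and $H^1_c(\Pi,\mathcal F^j)$ are the kernel and cokernel of the specialization map $\mathcal F^j_0\to\mathcal F^j_{-1}$, and the other groups vanish.

The Leray spectral sequence over $\Pi$ has only two columns, so it degenerates. By hypothesis, specialization is therefore injective for $j>w$ and surjective for $j\ge w$.

Thus $\mathcal F^j$ is lisse on $\mathbb A^1_{\mathbb C}$ for $j>w$. Also, the quotient of $\mathcal F^w$ by its subsheaf of sections supported at $0$ is lisse. By constructibility, both statements hold over $R$ after enlarging $M$. Over $\bar\kappa$, these lisse sheaves are constant, because $\mathbb A^1_{\bar\kappa}$ has no nontrivial tame covers.

Let $\mathcal L$ be the Artin–Schreier sheaf of $\bar\psi$, with coefficients in the ring of integers of $\mathbb Q_\ell(\zeta_p)$. Let $\bar{\mathcal L}$ be its reduction modulo the maximal ideal. Since $H^*_c(\mathbb A^1_{\bar\kappa},\bar{\mathcal L})=0$, the group $H^i_c(\mathbb A^1_{\bar\kappa},\mathcal F^j\otimes\bar{\mathcal L})$ vanishes in each of the following cases:

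- $j>w$;
- $j=w$ and $i\ge1$;
- $i\ge2$ and $j$ arbitrary, because $\mathcal F^j$ is tame at infinity and $\bar{\mathcal L}$ is totally wild there.

Therefore $H_c^j(V_{\bar\kappa},g^*\bar{\mathcal L})=0$ for $j>w$. By Nakayama's lemma, the same holds with $\mathcal L$ in place of $\bar{\mathcal L}$.

The Frobenius eigenvalues on $H^j_c$ have absolute value at most $q^{j/2}$ [Del, 3.3.1]. The sum of the Betti numbers is bounded independently of $(\kappa,\bar\psi)$ [Ka, Theorem 12]. The trace formula gives the result. ∎

Put
$$s_m(\kappa,\bar\psi)=q^{-mn}\sum_{\substack{x\in(\kappa[t]/t^m)^n\\x(0)\in Z(\kappa)}}\bar\psi\big([t^{m-1}]f(x)\big).$$
The rescaling $x(t)\mapsto x(\lambda t)$ multiplies the phase by $\lambda^{m-1}$. So (3.1) and Lemma 4.1 give the following.

**Corollary 4.2.** *Let $\sigma$ be admissible and $m\ge2$. There are $C_m,p_m$ such that $|s_m(\kappa,\bar\psi)|\le C_mq^{-m\sigma}$ whenever $\operatorname{char}\kappa\ge p_m$.*

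## 5. Proofs of the main results

It remains to pass to arbitrary local fields and to make $C_m$ and $p_m$ uniform in $m$. For $\psi$ of conductor $m$, define $\bar\psi$ on $\kappa$ by $\bar\psi(\bar c)=\psi(\varpi^{m-1}c)$.

### 5.1. A formula from the resolution

Let $m\ge2$ and fix a positive rational number $\sigma\le\sigma_Z(h)$.

A residue class $\bar x$ with $\nabla f(\bar x)\ne0$ contributes zero to $S^Z_{L,\psi}$. So we may assume that $Z$ lies in the critical locus.

For large $p$, each value $f(\bar x)$ with $\bar x\in Z(\kappa)$ is then a simple root of $P$ modulo $\varpi$. It lifts to a root $c\in\mathcal O_L$ of one irreducible factor $P_j$ of $P$. Thus $S^Z_{L,\psi}$ is a sum of at most $\deg P$ terms. Each term is $\psi(c)$ times the integral attached to $f-c$ and $Z\cap\{f=c\}$. These data are defined over the number field $K[T]/(P_j)$, and $h$ is a resolution for them.

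We may therefore assume that $f$ vanishes on $Z$, with coefficients in a ring $R$ as in Section 4.

The following computation is essentially Denef's [Den, §3]. Spread out $h$ over $R$ and invert all the $N_i$. Partition $h^{-1}(Z)$ into finitely many affine locally closed pieces $T$, each with nonempty generic fibre. Choose them so that on each $T$:

- the set $I$ of divisors through a point is constant;
- there is a chart containing $T$ in which $f\circ h=\varepsilon\prod_{i\in I}y_i^{N_i}$, with $\varepsilon$ a unit.

Let $I'\subset I$ be the set of essential indices, and fix $\bar y\in T(\kappa)$. The points of $Y(\mathcal O_L)$ reducing to $\bar y$ are parametrized by $(\varpi\mathcal O_L)^n$. The pulled-back measure is $\prod_{i\in I}|y_i|^{\nu_i-1}dy$. Since $p\nmid N_i$, we can make $\varepsilon$ constant on this disc by multiplying one coordinate by a unit.

Below, $k$ runs over $\mathbb Z_{\ge1}^{I'}$ and records the orders of the essential coordinates.

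If $I'\neq I$, integrate first over the unique inessential coordinate. The result vanishes unless $N(k)\ge m-1$. The disc contributes
$$q^{-n}(q-1)^{|I'|}\sum_{N(k)\ge m-1}q^{-\nu(k)}.$$

If $I'=I$, the terms with $N(k)<m-1$ again vanish. To see this, multiply one $y_i$ by $1+c\varpi^{m-1-N(k)}$ and average over $c\in\mathcal O_L$. The disc contributes
$$q^{-n}(q-1)^{|I|}\sum_{N(k)\ge m}q^{-\nu(k)}\;+\;q^{-n}\sum_{u\in(\kappa^\times)^I}\bar\psi\Big(\varepsilon(\bar y)\prod u_i^{N_i}\Big)\sum_{N(k)=m-1}q^{-\nu(k)}.$$

In every term, $\nu(k)\ge\sigma N(k)\ge(m-1)\sigma$. At most $j^{n-1}$ vectors $k$ have $\nu(k)=j$. Summing over $\bar y$ and $T$ gives
$$S^Z_{L,\psi}=\sum_{\alpha\in\mathcal A}\ \sum_{j\ge(m-1)\sigma}c_m(\alpha,j)\,q^{-j}\,U_\alpha(\kappa,\bar\psi).\tag{5.1}$$
Here:

- $\mathcal A$ is a finite set independent of $m$, $L$ and $\psi$;
- the integers $c_m(\alpha,j)$ are independent of $L$ and $\psi$, and $0\le c_m(\alpha,j)\le j^{n-1}$;
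- $U_\alpha(\kappa,\bar\psi)=q^{-n}\sum_{v\in V_\alpha(\kappa)}\bar\psi(g_\alpha(v))$, where $V_\alpha=T\times\mathbb G_m^{I'}$ has fibres of dimension at most $n$, and $g_\alpha$ is $0$ or $\varepsilon\prod u_i^{N_i}$.

Formula (5.1) holds for all $p$ above a bound independent of $m$. Its right side depends only on $(m,\kappa,\bar\psi)$. Applying it to the field $\kappa((t))$ shows that
$$S^Z_{L,\psi}=s_m(\kappa,\bar\psi).$$

### 5.2. Proof of Theorem A for $m\ge2$

Let $\kappa_r$ be the extension of $\kappa$ of degree $r$, and put $\bar\psi_r=\bar\psi\circ\operatorname{Tr}$. By the trace formula, [Del] and [Ka],
$$U_\alpha(\kappa_r,\bar\psi_r)=\sum_\gamma\pm\gamma^r,\qquad0<|\gamma|\le1.$$
The number of terms is bounded independently of $(\kappa,\bar\psi)$.

Since $\sigma$ is rational, the set $\Theta=(0,\sigma]\cap(\mathbb Z+\mathbb Z\sigma)$ is finite. For $\alpha\in\mathcal A$ and $\theta\in\Theta$, define a sequence indexed by $r\ge1$:
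$$X_{\alpha,\theta}(r)=\sum_{\gamma\,:\,|q^\theta\gamma|>1}\pm(q^\theta\gamma)^r.$$
These sequences depend on $(\kappa,\bar\psi)$ but not on $m$.

Define $v_m\in\mathbb Z^{\mathcal A\times\Theta}$ by $v_m(\alpha,\theta)=c_m(\alpha,m\sigma-\theta)$, interpreted as $0$ if $m\sigma-\theta\notin\mathbb Z$. These vectors depend on $m$ but not on $(\kappa,\bar\psi)$.

Formula (5.1) gives
$$q^{rm\sigma}s_m(\kappa_r,\bar\psi_r)=\sum_{\alpha,\theta}v_m(\alpha,\theta)X_{\alpha,\theta}(r)+O(m^{n-1}),\tag{5.2}$$
with an implied constant independent of $m,r,\kappa,\bar\psi$. Indeed, the omitted terms with $j<m\sigma$ are bounded in number, and each is $O(m^{n-1})$. The terms with $j\ge m\sigma$ contribute
$$O\Big(\sum_{j\ge m\sigma}j^{n-1}2^{m\sigma-j}\Big)=O(m^{n-1}).$$

The vectors $v_m$, for $m\ge2$, span a finite-dimensional rational vector space. Choose $v_{m_1},\dots,v_{m_e}$ that span it, and assume $p\ge\max_ip_{m_i}$.

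For $m=m_i$, Corollary 4.2 shows that the left side of (5.2) is bounded as $r\to\infty$. So the sum on the right is bounded too. That sum is a finite linear combination of sequences $\beta^r$ with $|\beta|>1$. A bounded combination of this kind is identically zero, since its generating series has no pole in the open unit disc.

The sum in (5.2) thus vanishes for $m_1,\dots,m_e$. By linearity it vanishes for every $m\ge2$. Taking $r=1$ and $\sigma=\sigma_Z(h)$ gives the required bound. ∎

### 5.3. The case $m=1$

This case is essentially known [Cl], but it follows quickly from the above. Let $f$ be weighted homogeneous, let $Z=\mathbb A^n$, and let $\sigma$ be admissible.

If $f$ has no critical point, then $f=cx_i+g$ with $c\ne0$ and $g$ independent of $x_i$. The sum then vanishes for large $p$.

Otherwise, let $s$ be the dimension of the critical locus $\Sigma$. For $m=2$, the phase on jets $x+tx'$ is $\nabla f(x)\cdot x'$. The complement of $\Sigma\times\mathbb C^n$ is null, so $H^*_c(\Gamma)=H^*_c(\Sigma\times\mathbb C^n)$. This is nonzero in degree $2s+2n$. By (3.1),
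$$n-s\ge2\sigma.$$

By homogeneity, $\{\operatorname{Re}f>0\}$ is homotopy equivalent to the Milnor fibre of $f$ at $0$. That fibre is $(n-s-2)$-connected [KaM]. Alexander duality gives $H^j_c(\{\operatorname{Re}f\le0\})=0$ for $j>n+s$. Lemma 4.1 now bounds the normalized sum by
$$Cq^{-(n-s)/2}\le Cq^{-\sigma}.$$
This completes the proof of Theorem A. With Proposition 2.3, it also proves the case $m=1$ of Theorem C. ∎

### 5.4. Proof of Corollary B

Let $\sigma<\sigma(h)$. For all sufficiently large $p$ and all $m\ge1$, we have $Cm^{n-1}\le p^{m(\sigma(h)-\sigma)}$. For these primes, Theorem A bounds the normalized sum modulo $p^m$ by $p^{-m\sigma}$, with constant $1$. This holds for $m\ge2$, and also for $m=1$ if $f$ is weighted homogeneous.

For each of the finitely many remaining primes, Igusa's fixed-prime estimate gives the bound $C_pp^{-m\sigma}$. See [Ig] or [Den, §1.4], applied near each critical fibre.

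By the Chinese remainder theorem, the sum modulo $N$ is a product of such sums over the prime powers exactly dividing $N$. Multiplying the bounds proves the corollary. ∎

### 5.5. Proof of Theorem C for $m\ge2$

Take $p$ so large that $0$ is the only critical point of $f$ over $\bar\kappa$. All other residue classes contribute zero, so we may assume $Z=\{0\}$. Put $\sigma=\sum w_i/d$ and $b=m-1$.

The Taylor expansion in Proposition 2.3 is valid with $\varpi$ in place of $t$. It shows that the region $\min_i\operatorname{ord}(x_i)/w_i<b/d$ contributes zero to the integral. Hence
$$S^{\{0\}}_{L,\psi}=q^{-\sum_i\lceil bw_i/d\rceil}\cdot q^{-n}\sum_{y\in\kappa^n}\bar\psi(f^{(b)}(y)),$$
where $f^{(b)}$ is obtained from $f$ by setting $x_i=0$ whenever $d\nmid bw_i$.

It follows that $S^{\{0\}}_{L,\psi}=s_m(\kappa,\bar\psi)$, and that $q^{m\sigma}s_m(\kappa,\bar\psi)$ is periodic in $m\ge2$ with period $d$. By Proposition 2.3, $\sigma$ is admissible. Corollary 4.2, applied to $m=2,\dots,d+1$, proves the theorem. ∎

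## References

- **[BFLN]** N. Budur, J. Fernández de Bobadilla, Q. T. Lê, H. D. Nguyen, *Cohomology of contact loci*, J. Differential Geom. 120 (2022).
- **[CaN]** W. Castryck, K. H. Nguyen, *New bounds for exponential sums with a non-degenerate phase polynomial*, J. Math. Pures Appl. 130 (2019).
- **[Cl]** R. Cluckers, *Exponential sums: questions by Denef, Sperber, and Igusa*, Trans. Amer. Math. Soc. 362 (2010).
- **[CMN]** R. Cluckers, M. Mustață, K. H. Nguyen, *Igusa's conjecture for exponential sums: optimal estimates for non-rational singularities*, Forum Math. Pi 7 (2019).
- **[CN]** R. Cluckers, K. H. Nguyen, *Combining Igusa's conjectures on exponential sums and monodromy with semicontinuity of the minimal exponent*, Algebra Number Theory 18 (2024).
- **[Del]** P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS 52 (1980).
- **[Den]** J. Denef, *Report on Igusa's local zeta function*, Séminaire Bourbaki, exposé 741 (1991).
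- **[DL]** J. Denef, F. Loeser, *Germs of arcs on singular algebraic varieties and motivic integration*, Invent. Math. 135 (1999).
- **[DS]** J. Denef, S. Sperber, *Exponential sums mod $p^n$ and Newton polyhedra*, Bull. Belg. Math. Soc., suppl. (2001).
- **[Ha]** A. Hatcher, *Algebraic Topology*, Cambridge University Press, 2002.
- **[Ig]** J. Igusa, *Lectures on Forms of Higher Degree*, Tata Institute Lectures 59, 1978.
- **[Ka]** N. Katz, *Sums of Betti numbers in arbitrary characteristic*, Finite Fields Appl. 7 (2001).
- **[KaM]** M. Kato, Y. Matsumoto, *On the connectivity of the Milnor fiber of a holomorphic function at a critical point*, Manifolds–Tokyo 1973, University of Tokyo Press, 1975.
- **[KoM]** J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge University Press, 1998.
- **[Mu]** M. Mustață, *Singularities of pairs via jet schemes*, J. Amer. Math. Soc. 15 (2002).
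- **[Ng]** K. H. Nguyen, *Uniform estimate of Lang–Weil type for counting points of schemes over finite rings*, arXiv:2610.01748.
- **[NV]** K. H. Nguyen, W. Veys, *On the motivic oscillation index and bound of exponential sums modulo $p^m$ via the analytic isomorphism*, J. Math. Pures Appl. 157 (2022).
- **[NY]** K. H. Nguyen, T. Yasuda, *On Igusa's conjectures for weighted homogeneous polynomials with isolated singularities*, arXiv:2610.12222.
- **[Sa]** C. Sabbah, *Kodaira–Saito vanishing for the irregular Hodge filtration*, arXiv preprint, January 2024.
- **[Se]** P. Seidel, *The equivariant pair-of-pants product in fixed point Floer cohomology*, Geom. Funct. Anal. 25 (2015).
- **[SE]** N. Steenrod, D. Epstein, *Cohomology Operations*, Annals of Mathematics Studies 50, 1962.
- **[SZ]** E. Shelukhin, J. Zhao, *The $\mathbb Z/(p)$-equivariant product-isomorphism in fixed point Floer cohomology*, J. Symplectic Geom. 19 (2021).
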